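# Backward self-similar blow-up for the two-dimensional inviscid Boussinesq equations at every exponent $-1<\alpha<-1/2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study backward self-similar solutions of the two-dimensional inviscid Boussinesq equations in the whole plane that concentrate on the length scale $(-t)^{1/(1+\alpha)}$, $\alpha>-1$. Apart from the endpoint $\alpha=-1/2$, we determine all exponents that admit a classical profile with sublinear velocity:

- For $\alpha>-1/2$, only uniform flows exist.
- For **every** $-1<\alpha<-1/2$, there is a continuum of blow-up solutions with $C^{1,\gamma}$ profiles.

The construction uses no boundary, no force and no computer assistance. It builds up the strain at the singular point slowly, across many scales of a strongly unstable stratification.

## 1. Introduction

The inviscid Boussinesq equations

$$u_t+u\cdot\nabla u+\nabla p=-\rho e_2,\qquad \nabla\cdot u=0,\qquad \rho_t+u\cdot\nabla\rho=0\tag{1.1}$$

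govern the velocity $u$, pressure $p$ and density $\rho$ of a planar ideal fluid under gravity. They are also the standard model for axisymmetric Euler flows with swirl away from the axis.

### 1.1. Self-similar solutions

For $\alpha>-1$, put $c=1/(1+\alpha)$. A backward self-similar solution is one of the form

$$(u,p,\rho)(x,t)=\big((-t)^{c-1}U,\ (-t)^{2c-2}P,\ (-t)^{c-2}R\big)\big(x/(-t)^c\big),\qquad t<0.\tag{1.2}$$

With $V=cx+U$, its profile solves

$$(1-c)U+V\cdot\nabla U+\nabla P=-Re_2,\qquad \nabla\cdot U=0,\qquad V\cdot\nabla R=(c-2)R.\tag{1.3}$$

Scaling does not fix $\alpha$. Abe, Ginsberg and Jeong [AGJ, Question 1.1] asked for which exponents self-similar solutions exist, and studied the stationary ones. Their solutions for $-1<\alpha<-1/2$ are singular at all times. For the formation of singularities, the relevant form of the question is the following.

**Question 1.1.** For which $\alpha>-1$ does (1.3) have a non-trivial classical solution with $U(x)=o(|x|)$ at infinity?

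The growth condition excludes linear flows, whose gradient blows up everywhere at once.

### 1.2. The statement of the main result

We use the symmetries of [AGJ]:

$$U_1\text{ is odd in }x_1\text{ and even in }x_2,\qquad U_2,R\text{ are even in }x_1\text{ and odd in }x_2.\tag{1.4}$$

**Theorem 1.2.** *The following holds for (1.3) in $\mathbb R^2$.*

*(i) Let $\alpha>-1/2$. If $(U,P,R)\in C^1$ is a solution with $U=o(|x|)$, then $R\equiv0$ and $U$ is constant.*

*(ii) Let $-1<\alpha<-1/2$. There exist $\gamma\in(0,1)$ and $G_*>0$ such that, for every $G_0\ge G_*$, there is a solution $(U,P,R)\in C^{1,\gamma}_{\rm loc}$ satisfying (1.4),*

$$\nabla U(0)=\operatorname{diag}(2,-2),\qquad \nabla R(0)=G_0e_2,\qquad x\cdot V\ge\tfrac{c-2}{2}|x|^2,\tag{1.5}$$

$$|U|\le C\langle x\rangle^{-\alpha},\qquad |\nabla U|\le C\langle x\rangle^{-\gamma},\qquad |\nabla R|\le C\langle x\rangle^{-2\alpha-2}.\tag{1.6}$$

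Part (i) is elementary and is close to the non-existence theorems of Chae [Ch]. The new result is (ii).

**Remark 1.3** (The singularity). The solutions (1.2) given by (ii) are classical for $t<0$. They satisfy $\|\nabla^\perp\cdot u(t)\|_\infty=C/|t|$ with $C>0$, and $\nabla\rho(0,t)=G_0e_2/t^2$. By (1.6), the gradients stay bounded away from the origin, and $\rho(t)$ converges as $t\to0$ to a homogeneous function of degree $-2\alpha-1$. The limit is non-zero because $\rho$ is transported. Thus density cusps of every order in $(0,1)$ form in finite time.

**Remark 1.4** (The family). Different values of $G_0$ are not related by the scaling $(U,R)\mapsto r^{-1}(U,R)(r\,\cdot)$. By (1.4), the profiles also solve the problem in the half-plane with the slip condition.

**Remark 1.5** (Limitations). We do not decide the endpoint $\alpha=-1/2$. The exponent $\gamma$ is small, and we make no claim about $C^\infty$ profiles. The profiles have infinite energy, and we do not study their stability or truncation.

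### 1.3. Relevant works

**Self-similar blow-up.** Elgindi and Jeong [EJ] found scale-invariant blow-up in corner domains. Following Elgindi [E], Chen and Hou [CH1] obtained asymptotically self-similar $C^{1,\gamma}$ blow-up in a half-plane. The work closest to ours is that of Elgindi and Pasqualotto [EP]. They removed the boundary by means of the Rayleigh–Bénard instability, with computer assistance for one lemma. We use their symmetry class and the same instability.

The constructions in [CH1, EP] expand in $\gamma\sim1/c$, so they need $\alpha$ close to $-1$. The exact profiles of Shao, Wei, Zhang and Zhang [SWZZ] for swirl-free Euler flows are likewise obtained for $c$ sufficiently large.

In a half-plane, Chen and Hou [CH2] gave a computer-assisted proof of smooth, nearly self-similar blow-up with $c\approx2.92$. Numerical work [W1, W2] finds a smooth profile at this exponent and suggests a discrete sequence of further ones with $c\downarrow2$. Theorem 1.2 shows that no such quantization occurs among classical profiles in the plane.

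**Cascades.** Smooth solutions of (1.1) without boundary are now known to blow up, by work of Chen, Hou and Xiang and of Shao, Wei and Zhang; see the account in [SWZ]. Those proofs develop the cascade method of Córdoba, Martínez-Zoroa and their collaborators, and the Euler construction [O]. They do not produce self-similar solutions.

### 1.4. Ideas of the proof

Let $c>2$, which is the range in (ii). For $0\le a\le2$, the fields

$$U=a(x_1,-x_2),\qquad R=x_2^{(c-2)/(c-a)}$$

solve (1.3) for $x_2>0$. The case $a=2$ is smooth at the origin, and the case $a=0$ has the right growth at infinity. We connect them by letting $a$ vary over $L\gg1$ units of $\log x_2$.

The small parameter is therefore $1/L$ rather than $1/c$, and this is why every exponent is reached. The cost is that $G=R/x_2$ changes by a factor exponential in $L$, so all estimates must be uniform in $G$. The transition takes place along the curve $x_1=\sqrt G\,x_2$, where the flow is nearly hydrostatic. There are three steps.

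(I) We reduce (1.3) to one scalar equation, whose frozen-coefficient form can be solved without loss of derivatives.

(II) We show that the frozen equation is coercive, uniformly in $G$. This uses that heavy fluid lies above light fluid.

(III) The vorticity carried to infinity by each trajectory remains free. We show that one thin filament of it changes the strain at the origin by a non-zero amount. We superpose $L$ filaments of strength $2/L$ and apply a fixed point theorem.

Several ideas come from earlier work. Accumulating strain over many scales goes back to [E]. Coercive boundary value problems in time for ideal fluids appear in [B1, O]. Testing with the vorticity divided by a background gradient is familiar from hydrostatic flows [B2, MW]. Fixed point constructions of profiles appear in [HQWW, SWZZ].

### 1.5. Organization of the paper

Section 2 proves non-existence. Section 3 derives the scalar equation and defines the admissible set. Section 4 solves the linear problem. Section 5 completes the proof of existence.

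## 2. The non-existence of self-similar solutions for $\alpha>-1/2$

*Proof of Theorem 1.2 (i).* Here $0<c<2$. Let $\Phi_\tau$ be the flow of $V$. Backward trajectories are bounded, because $x\cdot V>0$ for large $|x|$. Hence $R(x)=e^{(c-2)\tau}R(\Phi_{-\tau}x)\to0$ as $\tau\to\infty$, and $R\equiv0$.

The continuous function $\omega=\nabla^\perp\cdot U$ then solves $V\cdot\nabla\omega+\omega=0$ in distributions. Since $V\in C^1$, this gives $\omega(x)=e^{-\tau}\omega(\Phi_{-\tau}x)\to0$. Thus $U$ is harmonic and sublinear, and so it is constant. ∎

## 3. The admissible velocities and densities

From now on $c>2$. Until Section 5.2 we work in the quadrant $x_1,x_2>0$.

### 3.1. The scalar profile equation

Put $U=(\partial_2\psi,-\partial_1\psi)$, $\Omega=\Delta\psi$ and $D=V\cdot\nabla$. Taking the curl turns (1.3) into

$$(D+1)\Omega=\partial_1R,\qquad DR=(c-2)R.\tag{3.1}$$

When $R>0$ and $V_2>0$, define

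$$Sf=\frac{V_2^2}{(c-2)R}\,(D+c+2)\frac{f}{V_2}.$$

**Lemma 3.1.** *If $DR=(c-2)R$, then $S\partial_1R=\partial_1^2\psi$.*

*Proof.* We have

$$(D+2+\partial_1\partial_2\psi)\partial_1R=\partial_1^2\psi\,\partial_2R,\qquad DV_2=(c-\partial_1\partial_2\psi)V_2-V_1\partial_1^2\psi .$$

Together these give $V_2^2(D+c+2)(\partial_1R/V_2)=\partial_1^2\psi\,DR$. ∎

We will therefore freeze $(V,R)$, solve the linear equation

$$\partial_1^2\tilde\psi=S(D+1)\Delta\tilde\psi,\tag{3.2}$$

and look for a fixed point $\tilde\psi=\psi$.

We use the coordinates $X=(\xi,\eta)=(\log x_1,\log x_2)$ and write $\psi=x_1x_2g$. Then

$$D=v_1\partial_\xi+v_2\partial_\eta,\qquad v=(c+g+g_\eta,\ c-g-g_\xi).$$

We also set

$$m=\frac{x_2}{x_1},\qquad G=\frac R{x_2}=e^\lambda,\qquad z=\frac1{m\sqrt G},$$

$$W=g_{\xi\eta},\qquad A=g_\eta+g_{\eta\eta}=m\,\partial_2^2\psi,\qquad B=g_\xi+g_{\xi\xi}=m^{-1}\partial_1^2\psi.$$

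Until Section 5.2, gradients, integrals and function spaces refer to $X\in\mathbb R^2$. The symbols $\partial_1,\partial_2,\Delta$ keep their physical meaning. We write $|f|_k=|f|_k(X)$ for the $H^k$ norm of $f$ on the unit disc centered at $X$.

### 3.2. The convex set

The parameters are chosen in the following order:

1. a small $\nu>0$, fixed in Section 4;
2. a large $M$, fixed in Section 5;
3. a large integer $L$;
4. any $G_0\ge G_*:=e^{L^2}$.

Constants $C$ depend only on $c$ and $\nu$, and constants $C_M$ depend also on $M$. In this section, $\varepsilon$ denotes quantities bounded by $C_ML^{-1/2}$.

Let $I=[-L,0]$ and define

$$a_0(\eta)=\min\{2,\max\{0,-2\eta/L\}\},\qquad \lambda_0(\eta)=\log G_0+\int_{-\infty}^\eta\frac{a_0-2}{c-a_0},\qquad \xi_0=\eta+\frac{\lambda_0}2 .$$

Then $\xi_0'=\theta(a_0)$, where

$$\theta(a)=1-\frac{2-a}{2(c-a)}\in(\tfrac12,1],\qquad (c+a)-\theta(a)(c-a)=1+\tfrac32a.\tag{3.3}$$

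Put $\zeta=\xi-\xi_0(\eta)$, $\Sigma=\{\zeta=0,\ \eta\in I\}$ and $w=e^{-\nu\operatorname{dist}(X,\Sigma)}$. Note that $w\le e^{-\nu|\zeta|/2}$.

Let $\mathcal K$ be the set of functions $g(\xi,\eta)=\int_\xi^\infty\!\int_\eta^\infty W$ such that, with $a(\eta)=g(-\infty,\eta)$,

$$|W|_6\le L^{-1/2}w,\qquad |A|_6+|mB|_6\le L^{-1/2}w\,(1+e^{-\zeta}),\tag{3.4}$$

$$|a(\eta)-a_0(\eta)|\le ML^{-1}e^{-\nu\operatorname{dist}(\eta,I)}.\tag{3.5}$$

In particular, $\iint W=2$.

Fix a smooth function $\chi\ge0$ supported in the unit disc, with integral one. For $M\ge C$ and $L$ large, the choice

$$W=\frac2L\sum_{j=1}^L\chi\big(X-(\xi_0(-j),-j)\big)$$

defines an element of $\mathcal K$. Indeed, $A$ and $B$ are then $O(1/L)$. The function $A$ lives to the left of $\Sigma$, and $B$ lives below $\Sigma$, where $m\le Cw$.

The set $\mathcal K$ is convex and bounded in $H^7_{\rm loc}$. By weak lower semicontinuity and dominated convergence, it is compact in $C^4_{\rm loc}$.

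Let $\ell=\max\{\xi-\xi_0(-L),\ \eta+L\}$, so that $\Sigma\subset\{0\le\ell\le L\}$.

**Lemma 3.2.** *Every $g\in\mathcal K$ satisfies $-\varepsilon\le g\le2+\varepsilon$ and*

$$|g_\xi|_6\le\varepsilon\min\{1,e^{\nu\zeta/2}\},\qquad |g_\eta|_6\le\varepsilon\min\{1,e^{-\nu\zeta/2}\},\tag{3.6}$$

$$|g-2|+|\nabla g|\le CLe^{\nu\ell/2}\ \ (\ell\le0),\qquad |g|+|\nabla g|\le CLe^{-\nu(\ell-L)/2}\ \ (\ell\ge L).\tag{3.7}$$

*Moreover, $D\zeta\ge1/2$ on $\{\zeta\le0\}$. On $\{\zeta\ge0\}$, the function $\zeta'=\xi_0^{-1}(\xi)-\eta\in[\zeta,2\zeta]$ satisfies $D\zeta'\ge1/2$.*

*Proof.* The bounds (3.6) follow from $g_\xi=-\int_\eta^\infty W$ and $g_\eta=-\int_\xi^\infty W$. The quantities in (3.7) are integrals of $W$ over sets at distance at least $|\ell|$, respectively $\ell-L$, from $\Sigma$.

By (3.5) and (3.6), $g=a_0(\eta)+O(\varepsilon)$ on $\{\zeta\le0\}$, and $g=a_0(\xi_0^{-1}(\xi))+O(\varepsilon)$ on $\{\zeta\ge0\}$. The remaining claims follow from (3.3). ∎

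Thus every trajectory of the flow $\Phi_\tau$ of $D$ crosses $\{\zeta=0\}$ exactly once, and $|\zeta|$ grows linearly away from the crossing. Also, $\ell$ increases at a rate at least $(c-2)/2$.

### 3.3. The transport of the density

For $g\in\mathcal K$, define $R=x_2e^\lambda$ by

$$\lambda(X)=\log G_0+\int_{-\infty}^0(g+g_\xi-2)(\Phi_\tau X)\,d\tau.\tag{3.8}$$

The integral converges by (3.7). We have $D\lambda=c-2-v_2$, that is, $DR=(c-2)R$. The linear theory will use only this identity and the following properties.

- **(H1)** $|\nabla v|_5+|\nabla^2\lambda|_5\le\varepsilon$, $\ |v_\eta|_6\le\varepsilon(1+1/z)$, and $|mv_\xi|_6\le\varepsilon(1+m+1/z)$.
- **(H2)** $|v-(c+g,c-g)|\le\varepsilon$, $\ -\varepsilon\le g\le2+\varepsilon$, and $|\lambda_\xi|,|\lambda_\eta|\le1$.
- **(H3)** $G$ is bounded, and $G\ge1/\varepsilon$ wherever $g\ge1/10$.
- **(H4)** At a distinguished point $X_*$, we have $z=1$, $G\ge1/\varepsilon$ and $|\lambda_\xi|\le\varepsilon$.

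**Lemma 3.3.** *Let $g\in\mathcal K$ and let $L$ be large. Then (H1)–(H3) hold, $G\le G_0e^{CL}$, and*

$$C_M^{-1}(1+e^{-\zeta})\le1+1/z\le C_M(1+e^{-\zeta}).\tag{3.9}$$

*For $j=1,\dots,L$, the line $\eta=-j$ contains a point $X_j$ that satisfies (H4) and $\operatorname{dist}(X_j,\Sigma)\le C_M$.*

*Proof.* With $b=v_2/v_1$ and $k=(c-2-v_2)/v_1$, we have $\lambda_\xi+b\lambda_\eta=k$. Differentiating gives

$$(\partial_\xi+b\partial_\eta)\lambda_\xi=k_\xi-\frac{b_\xi}b(k-\lambda_\xi),\qquad (\partial_\xi+b\partial_\eta)\lambda_\eta=k_\eta-b_\eta\lambda_\eta.\tag{3.10}$$

We note that $v_\xi=(g_\xi+W,-B)$ and $v_\eta=(A,-g_\eta-W)$. By (3.6), $|\nabla v|_5\le\varepsilon$.

*The region $\zeta\le0$.* Define $\lambda_a$ in the same way as $\lambda_0$, with $a$ in place of $a_0$. By (3.5), $|\lambda_a-\lambda_0|\le CM$. Moreover,

$$D(\lambda-\lambda_a)=\frac{c-2}{c-a}(g+g_\xi-a),$$

and the right side is $O(\varepsilon e^{\nu\zeta/2})$ in $C^4$. Derivatives of the flow grow at most like $e^{\varepsilon|\tau|}$. Hence $\lambda-\lambda_a$ and $\lambda_\xi$ are $O(\varepsilon e^{\nu\zeta/2})$. In particular, $\log z=\zeta+O(M)$.

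By (3.4) and (3.6), $|v_\xi|_5+|v_{\xi\eta}|_5\le\varepsilon e^{\nu\zeta/2}$. Apply $\partial_\eta^i$, $i\le6$, to the first equation of (3.10), and use the $L^2$ energy inequality on tubes around trajectories. The commutators contribute a growth factor $e^{\varepsilon|\tau|}$, which the decay of the forcing dominates. Starting with zero data on $\zeta=-n$ and letting $n\to\infty$, we recover the unique decaying solution $\lambda_\xi$, with $|\partial_\eta^i\lambda_\xi|_0\le\varepsilon e^{\nu\zeta/2}$.

The equation itself gives the derivatives that involve $\xi$. Since $\lambda_\eta=(k-\lambda_\xi)/b$, we obtain

$$|\nabla^2\lambda|_5\le\varepsilon,\qquad -2/c-\varepsilon\le\lambda_\eta\le\varepsilon.\tag{3.11}$$

*The region $\zeta\ge0$.* Here $|v_\eta|_6\le\varepsilon e^{-\nu\zeta/2}$, which is integrable along trajectories. Apply $\partial_\eta^i$, $i\le6$, to the second equation of (3.10). Only $\eta$-derivatives of $b$ occur in the commutators, so there is no growth. Thus $\lambda_\eta$ changes by $O(\varepsilon)$ after the crossing, and its $\eta$-derivatives remain $O(\varepsilon)$ in the local $L^2$ norm. The equation again gives the other derivatives, and (3.11) holds here as well.

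*Conclusion.* From (3.11) and $\lambda_\xi=(c-2-v_2(1+\lambda_\eta))/v_1$ we get $|\lambda_\xi|,|\lambda_\eta|\le1$. Therefore $\partial_\xi\log z\in[1/2,3/2]$. This gives (3.9) and points $X_j$ with $z=1$ and $|\zeta|\le CM$. By (3.11), $|\lambda_\xi(X_j)|\le\varepsilon$. The rest of (H1) follows from (3.4) and (3.9).

Finally, (3.7) and (3.8) give $\lambda=\log G_0+O(L)$ on $\{\ell\le2L\}$. On $\{\ell\ge2L\}$ we have $g<1/10$ and $D\lambda<0$. Since $\log G_0\ge L^2$, the assertions about $G$ follow. ∎

## 4. The linear problem

In this section, $g,v,\lambda$ are coefficients that satisfy (H1)–(H4) and $D\lambda=c-2-v_2$. The symbols $\Omega,W,A,B$ refer to the unknown $\tilde\psi=x_1x_2\tilde g$. We put $d=\langle X-X_*\rangle$ and $\mathsf e=e^{-2\nu d}$.

**Proposition 4.1.** *There are $\nu,\varepsilon_0,C>0$, depending only on $c$, with the following property. If $\varepsilon\le\varepsilon_0$, then (3.2) has a solution with $\tilde g=\int_\xi^\infty\!\int_\eta^\infty W$, $\iint W=1$, and*

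$$|W|_6\le C\mathsf e,\qquad |A|_6+|mB|_6\le Cz^{-1/2}\mathsf e,\qquad |\Omega|_3\le C(\sup G)^{3/4}\mathsf e.\tag{4.1}$$

### 4.1. The weighted equation

Write $\Omega=G^{3/4}m^{1/2}h$ and $q=S(D+1)\Omega$. Then $q=G^{-1/4}m^{1/2}Th$, where

$$T=\frac{v_2^2}{c-2}(D+\mu_1)\frac1{v_2}(D-\mu_2),$$

$$\mu_2=-1-\tfrac34(c-2-v_2)+\tfrac12(v_1-v_2),\qquad \mu_1=c+1-v_2-\mu_2.$$

The operator $mTm^{-1}$ has the same form, with $\mu_1'=\mu_1+v_1-v_2$ and $\mu_2'=\mu_2-v_1+v_2$. Up to $O(\varepsilon)$,

$$\mu_1=\frac{2+3g}4,\qquad \mu_2=\frac{2+g}4,\qquad \mu_1'=\frac{2+11g}4,\qquad \mu_2'=\frac{2-7g}4.\tag{4.2}$$

Equation (3.2) says that $q=\partial_1^2\tilde\psi$, so we first solve $\Delta q=\partial_1^2\Omega$. Put

$$Q_\xi^\pm=\tfrac14-(\partial_\xi\pm\lambda_\xi/4)^2,\qquad Q_\eta^\pm=\tfrac14-(\partial_\eta\pm\lambda_\eta/4)^2.$$

Using $\partial_2^2(x_2^{1/2}f)=x_2^{-3/2}(\partial_\eta^2-\frac14)f$ and its analogue in $x_1$, we find

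$$\Delta q-\partial_1^2\Omega=x_2^{-2}G^{-1/4}m^{1/2}\mathcal Lh,$$

$$\mathcal Lh=-Q_\eta^-Th-m\,Q_\xi^-(mTh)+z^{-1}Q_\xi^+(h/z).\tag{4.3}$$

### 4.2. Bilinear form estimates

Let $\|\cdot\|$ be the $L^2(\mathbb R^2)$ norm, and define

$$\|h\|_E=\sum_{i,j\le1}\Big(\|\partial_\eta^iD^jh\|+\|\partial_\xi^iD^j(mh)\|\Big)+\sum_{i\le1}\|\partial_\xi^i(h/z)\|,\qquad \|h\|_{E^k}=\sum_{|\beta|\le k}\|\partial^\beta h\|_E.$$

Let $E^k$ be the completion of $C_c^\infty$ in this norm. Since $v_1,v_2\ge(c-2)/2$, the operator $D$ and either coordinate derivative control the full gradient. Hence

$$\|(1+m)h\|_{H^7}+\|h/z\|_{H^6}+\|\partial_\xi(h/z)\|_{H^6}\le C\|h\|_{E^6}.\tag{4.4}$$

Let $\|\cdot\|_*$ be the norm dual to $\|\phi\|+\|D\phi\|$. Bounded Lipschitz functions act boundedly on this norm, and $\|f\|_*+\|Df\|_*\le C\|f\|$. Consequently

$$\|\nabla f\|_*\le C\big(\|f\|+\min\{\|f_\xi\|,\|f_\eta\|\}\big).\tag{4.5}$$

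**Lemma 4.2.** *Let $i\le1$ and $|\beta|\le6$. Then*

$$\|[\partial_\eta^i\partial^\beta,T]h\|_*+\|[\partial_\xi^i\partial^\beta,mTm^{-1}](mh)\|_*\le C\varepsilon\|h\|_{E^6}.$$

*For $\beta=0$, the norm $E^6$ can be replaced by $E$.*

*Proof.* Put $Y=v_2^{-1}(D-\mu_2)h$ and $\partial'=\partial_\eta^i\partial^\beta$. The difference $\partial'Y-v_2^{-1}(D-\mu_2)\partial'h$ is a sum of products. Each consists of a derivative of order $j\ge1$ of a smooth function of $v$, and a derivative of $h$ of order at most $8-j$.

For $j\le6$, the Sobolev product inequality on unit discs bounds such a product in $L^2$ by $C\varepsilon\|h\|_{H^7}$. For $j=7$, the derivative of the coefficient contains $\partial_\eta$, so it has size $\varepsilon(1+1/z)$ by (H1). The other factor is then $h$ or $\nabla h$, and (4.4) applies. Thus the difference is $O(\varepsilon\|h\|_{E^6})$ in $L^2$. In particular, $Y$ and $Y_\eta$ are bounded in $H^6$.

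Next, commute $\partial'$ with $v_2^2(D+\mu_1)$. We get the same kind of products, with $Y$ in place of $h$. Those with $j\ge2$ are bounded in $L^2$ as before. For $j=1$, the coefficient is $O(\varepsilon)$ in $W^{1,\infty}$. It multiplies $f$ or $\nabla f$, where $f$ is a derivative of $Y$ of order at most six, and (4.5) applies.

The second commutator is treated in the same way, with $\xi$ and $\eta$ exchanged. For $j=7$ we use the bound on $mv_\xi$ in (H1). If $\beta=0$, only $j=1$ occurs. ∎

For $\delta>0$ and test functions $\phi$, define

$$\mathcal B(h,\phi)=\sum_{|\beta|\le6}\delta^{|\beta|}\big\langle\partial^\beta\big(\mathsf e^{-1}\mathcal L(\mathsf e h)\big),\partial^\beta\phi\big\rangle.$$

**Lemma 4.3.** *If $\delta$ is small, and then $\nu$ and $\varepsilon$ are small, $\mathcal B$ is bounded and coercive on $E^6$. The constants depend only on $c$ and $\delta$.*

*Proof.* *Step 1: $\langle\mathcal Lh,h\rangle\ge C^{-1}\|h\|_E^2$.* By (H1) and Lemma 4.2, we may integrate by parts as if $v$ and $\nabla\lambda$ were constant, at the cost of $C\varepsilon\|h\|_E^2$. With $\kappa=\lambda_\eta/4$, the first term of (4.3) contributes

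$$\int\frac{v_2}{c-2}\Big\{(\partial_\eta Dh)^2+(\tfrac14-\kappa^2)\big((Dh)^2+\mu_1\mu_2h^2\big)+\mu_1\mu_2h_\eta^2+2\kappa(\mu_1-\mu_2)h_\eta Dh\Big\}.$$

Since $|\kappa|\le1/4$, the integrand is positive definite when $(\mu_1-\mu_2)^2<3\mu_1\mu_2$. By (4.2), this holds for $0\le g\le2$.

The second term contributes the same expression with $mh,\xi,\mu_1',\mu_2'$ in place of $h,\eta,\mu_1,\mu_2$. By (4.2), its integrand is positive definite where $g\le1/10$. Elsewhere, the integrand controls the two squares that contain $D$, up to an error $C((mh)^2+(\partial_\xi(mh))^2)$.

The third term contributes

$$\int\Big\{(\partial_\xi(h/z))^2+\big(\tfrac14-\lambda_\xi^2/16\big)(h/z)^2\Big\}.$$

Since $h/z=\sqrt G\,mh$, this absorbs the error by (H3). The same integrations by parts give $|\langle\mathcal Lh,\phi\rangle|\le C\|h\|_E\|\phi\|_E$.

*Step 2: derivatives.* For $1\le|\beta|\le6$ we claim that

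$$|\langle[\partial^\beta,\mathcal L]h,\partial^\beta\phi\rangle|\le C\big(\varepsilon\|h\|_{E^6}+\|h\|_{E^{|\beta|-1}}\big)\|\partial^\beta\phi\|_E.$$

Move the outer derivative of each $Q$ onto the test function. There are three kinds of terms.

- Commutators with $T$ are covered by Lemma 4.2.
- Derivatives of the factors $m$ and $1/z$ give the lower-order term, together with terms that contain $\nabla^2\lambda$ and are $O(\varepsilon)$.
- Derivatives may fall on a coefficient $\nabla\lambda$ of $Q$. With one or two derivatives, that coefficient is $O(\varepsilon)$ in $W^{1,\infty}$ and multiplies a function bounded in $\|\cdot\|_*$. With more, at most four derivatives remain on $Th$ or $mTh$. These lie in $H^5$, so the product is $O(\varepsilon)$ in $L^2$. In the third term of (4.3), we use (4.4) directly.

This proves the claim. After summation with the weights $\delta^{|\beta|}$, the lower-order terms carry a factor $\delta^{1/2}$ and are absorbed.

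*Step 3: the weight.* Conjugation by $\mathsf e$ replaces $\nabla$ by $\nabla-2\nu\nabla d$. This preserves the form of $\mathcal L$. It changes the zeroth-order coefficients of the factors of $T$ and $Q$ by $O(\nu)$, and the derivatives of these changes obey the bounds used above with $C\nu$ in place of $\varepsilon$. The inequalities in Step 1 are strict, so Steps 1 and 2 persist for small $\nu$. ∎

### 4.3. The solution generated by one filament

By Lemma 4.3, $\mathcal Lh=0$ has only the zero solution in $\mathsf eE^6$. To get a non-trivial one, we prescribe vorticity that leaves along a tube of trajectories. Let $h_0$ solve

$$(D-\mu_2)h_0=\chi(X-X_*),$$

with $h_0=0$ upstream of the support of the right side.

**Lemma 4.4.** *There is a solution $h=h_0+h_1$ of $\mathcal Lh=0$ such that*

$$|(1+m)h_1|_7+|h/z|_6+|\partial_\xi(h/z)|_6+|(1+m)Th|_5+|\partial_\eta Th|_5\le C\mathsf e.\tag{4.6}$$

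*The function $\Omega=G^{3/4}m^{1/2}h$ satisfies the last bound in (4.1).*

*Proof.* We have $D\log z=1+\frac32g+O(\varepsilon)$. Hence $z\ge C^{-1}$ on the tube that supports $h_0$, and $|v_\eta|_6\le C\varepsilon$ there. Moreover,

$$(D+\mu_3)(h_0/z)=\chi(X-X_*)/z,\qquad \mu_3=D\log z-\mu_2=\tfrac12+\tfrac54g+O(\varepsilon),$$

and $\mu_3$ is an affine function of $v$.

As in Lemma 3.3, we commute with $\partial_\eta^i$, $i\le7$, and recover the $\xi$-derivatives from the equation. This gives $|h_0/z|_7\le Ce^{-\tau/3}$, where $\tau$ is the time along the tube. The width of the tube is at most $Ce^{C\varepsilon\tau}$, and $d\le C(1+\tau)$. So $\|\mathsf e^{-1}h_0/z\|_{H^7}\le C$ for small $\nu$.

The first two terms of $\mathcal Lh_0$ involve $h_0$ only through the compactly supported function $(D-\mu_2)h_0$. By the estimates of Section 4.2, $\mathcal B(\mathsf e^{-1}h_0,\cdot)$ is therefore bounded on $E^6$. The Lax–Milgram theorem gives $h_1$ with $\|\mathsf e^{-1}h_1\|_{E^6}\le C$ and

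$$\sum_{|\beta|\le6}(-\delta)^{|\beta|}\partial^{2\beta}\big(\mathsf e^{-1}\mathcal Lh\big)=0.$$

The function $\mathsf e^{-1}\mathcal Lh$ grows at most exponentially, at a rate independent of $\delta$. The symbol $\sum\delta^{|\beta|}k^{2\beta}$ has no zeros for $|\operatorname{Im}k|\le C^{-1}\delta^{-1/2}$. So for small $\delta$, which we now fix, the operator has a fundamental solution that decays faster than this growth. Thus $\mathcal Lh=0$.

The estimate (4.6) follows from (4.4) and the bounds on $Y$ and $Y_\eta$ in the proof of Lemma 4.2. It also bounds the part of $\Omega$ that comes from $h_1$. The part that comes from $h_0$ has size $C\,G(X_*)^{1/2}$ near $X_*$ and is annihilated by $D+1$ downstream. It therefore decays like $e^{-\tau/2}$ in the local $H^3$ norm. ∎

### 4.4. The stream function

**Lemma 4.5.** *There is a solution of (3.2) with $\Delta\tilde\psi=\Omega$ and $\tilde g=\int_\xi^\infty\!\int_\eta^\infty W$ that satisfies (4.1) and*

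$$|\tilde g_\xi|_5\le Cz^{1/2}\mathsf e,\qquad |\tilde g_\eta|_6\le Cz^{-1/2}\mathsf e.\tag{4.7}$$

*Proof.* We first obtain a second estimate for $q$. For $q'=z^{-1/2}Y$, the equation $\Delta q'=\partial_1^2\Omega$ reads

$$Q_\eta^+Y+m\,Q_\xi^+(mY)=m\,Q_\xi^+(h/z).$$

The left side is coercive for the norm $\|Y\|+\|Y_\eta\|+\|mY\|+\|\partial_\xi(mY)\|$. Repeating Lemmas 4.3 and 4.4 without the operator $T$ gives a solution with

$$|Y|_6+|mY|_6+|\partial_\xi(mY)|_6\le C\mathsf e.$$

The difference $q-q'$ is harmonic in the quadrant. Since $|\lambda(X)-\lambda(0)|\le|\xi|+|\eta|$, it is bounded by a multiple of

$$(|x|^{1/2}+|x|^{-1/2})\min\{m,1/m\}^{1/4}.$$

By odd reflection, removal of the singularity at the origin and Liouville's theorem, $q=q'$.

Now define

$$A=m(\Omega-q)=z^{-1/2}(h/z-mY),\qquad B=q/m=z^{1/2}Th.$$

These functions satisfy

$$|A|_6+|A_\xi|_6+|mB|_6\le Cz^{-1/2}\mathsf e,\qquad |B|_5+|B_\eta|_5\le Cz^{1/2}\mathsf e.\tag{4.8}$$

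The equation $\Delta q=\partial_1^2\Omega$ becomes $(\partial_\xi+\partial_\xi^2)A=(\partial_\eta+\partial_\eta^2)B$.

The partial derivatives of $\log z^{\pm1/2}$ are at most $3/4$ in modulus. Hence $1+\partial_\xi$ and $1+\partial_\eta$ are invertible in the weighted norms of (4.8), by integration from $-\infty$. Put

$$g^1=(1+\partial_\xi)^{-1}B,\qquad g^2=(1+\partial_\eta)^{-1}A.$$

Then $(1+\partial_\xi)(1+\partial_\eta)(g^1_\eta-g^2_\xi)=0$, so $g^1_\eta=g^2_\xi=:W$. By (4.8),

$$|W|_6+|W_\eta|_6\le Cz^{-1/2}\mathsf e,\qquad |W|_5+|W_\xi|_5\le Cz^{1/2}\mathsf e.$$

For $z\ge1$, the first bound gives $|W|_6\le C\mathsf e$. For $z\le1$, the second bound covers every derivative except $\partial_\eta^6W$. We estimate that one by interpolation between $\partial_\eta^5W$ and $\partial_\eta^7W$, and the powers of $z$ cancel.

Finally, $g^1\to0$ as $\eta\to\infty$, and $g^2\to0$ as $\xi\to\infty$. So $\tilde g=\int_\xi^\infty\!\int_\eta^\infty W$ has gradient $(g^1,g^2)$. Therefore $\partial_1^2\tilde\psi=q$ and $\partial_2^2\tilde\psi=\Omega-q$. ∎

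### 4.5. The non-vanishing of the strain

The number $\iint W$ is the strain that the filament induces at the origin.

**Lemma 4.6.** *If $\varepsilon$ is small, the solution of Lemma 4.5 satisfies $|\iint W|\ge C^{-1}$.*

*Proof.* Suppose not. Take a sequence of coefficients with $\varepsilon\to0$ and $\iint W\to0$, and translate $X_*$ to the origin. By (H1), (H2) and (H4), along a subsequence we have, locally uniformly,

$$v\to(c+a,c-a),\qquad m\to0,\qquad \log z\to\xi-\theta\eta,$$

for some $a\in[0,2]$ and $\theta=\theta(a)$.

The functions $h_0,h_1,\nabla\tilde g,W$ converge along a further subsequence and keep their bounds. In the limit, $T$ has constant coefficients given by (4.2), and

$$\iint W=0,\qquad A=z^{-3/2}h,\qquad B=z^{1/2}Th.$$

*Reduction to an ordinary differential equation.* Put $\bar F(s)=\int F(s+\theta\eta,\eta)\,d\eta$. Under this averaging, $\partial_\xi$, $\partial_\eta$ and $D$ become $\partial_s$, $-\theta\partial_s$ and $n\partial_s$, where $n=1+\frac32a$.

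Let $k=\overline{\tilde g_\xi}$ and $k_2=\overline{\tilde g_\eta}$. Then $\bar W=-\theta k'=k_2'$, and $k(-\infty)=k_2(+\infty)=0$ by (4.7). Since $\int\bar W=0$, we have $k_2=-\theta k$. Moreover, $k$ and its first four derivatives are $O(e^{-\nu|s|})$.

Now $\bar B=(\partial_s+1)k$ and $\bar A=\theta(\theta\partial_s-1)k$. Inserting these in $B=z^{1/2}T(z^{3/2}A)$ gives

$$(\partial_s+1)k=K e^{2s}(\partial_s+2)(\partial_s+r)(\partial_s-1/\theta)k,\tag{4.9}$$

where $K=\frac{c-a}{c-2}n^2\theta^2>0$ and $r=(1+2a)/n\ge1$. In particular, $k=O(e^{(2+\nu)s})$ as $s\to-\infty$.

*The equation forces $k=0$.* The transform $\hat k(\sigma)=\int ke^{-\sigma s}\,ds$ is holomorphic in the strip $-\nu<\operatorname{Re}\sigma<2+\nu$ and bounded on closed substrips. For $|\operatorname{Re}\sigma|<\nu$, (4.9) gives

$$(\sigma+3)\hat k(\sigma+2)=K(\sigma+2)(\sigma+r)(\sigma-1/\theta)\hat k(\sigma).$$

The same recurrence is solved by

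$$\Pi(\sigma)=(4K)^{\sigma/2}\,\frac{\Gamma\big(\frac{\sigma+2}2\big)\,\Gamma\big(\frac{\sigma+r}2\big)\,\Gamma\big(\frac{\sigma-1/\theta}2\big)}{\Gamma\big(\frac{\sigma+3}2\big)}.$$

Therefore $\hat k/\Pi$ extends to an entire function of period $2$. By Stirling's formula, it grows at most like $e^{\pi|\operatorname{Im}\sigma|/2}$ times a polynomial. Its Laurent series in $e^{i\pi\sigma}$ is thus a constant. This constant is zero, because $\Pi$ has a pole at $\sigma=1/\theta\in[1,2)$.

Hence $k=0$, so $\bar A=0$ and $\bar h=0$. On the other hand, $\bar h_1$ is bounded, while $(n\partial_s-\mu_2)\bar h_0=\bar\chi\ge0$. So $\bar h_0$ is a positive multiple of $e^{\mu_2s/n}$ for large $s$, with $\mu_2\ge1/2$. This is a contradiction. ∎

*Proof of Proposition 4.1.* Divide the solution of Lemma 4.5 by $\iint W$ and apply Lemma 4.6. ∎

## 5. The existence of self-similar solutions for $-1<\alpha<-1/2$

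### 5.1. The fixed point

We use the Kakutani–Fan–Glicksberg theorem [F, G]: a set-valued map from a non-empty compact convex subset of a locally convex Hausdorff space into itself, with non-empty convex values and closed graph, has a fixed point.

**Proposition 5.1.** *For $M$ large, and then $L$ large, there is $g\in\mathcal K$ such that $\psi=x_1x_2g$ and the density (3.8) solve (3.1) in the quadrant. Moreover, $|\Omega|_3\le K_0e^{-\nu|X|}$ for some constant $K_0$.*

*Proof.* For $g\in\mathcal K$, let $\mathcal F(g)$ be the set of $\tilde g\in\mathcal K$ such that $\tilde\psi=x_1x_2\tilde g$ solves (3.2), with the coefficients determined by $g$, and $|\Delta\tilde\psi|_3\le K_0e^{-\nu|X|}$. This set is convex.

The graph of $\mathcal F$ is closed in $C^4_{\rm loc}$. Indeed, (3.2) involves only $v,\nabla v,\lambda$ and four derivatives of $\tilde g$. By (3.7) and (3.8), $\lambda$ depends continuously on $g$, locally uniformly in $X$.

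*The set $\mathcal F(g)$ is not empty.* Apply Proposition 4.1 at the points $X_j$ of Lemma 3.3. Call the solutions $\tilde g_j$, with mixed derivatives $W_j$, and put

$$\tilde g=\frac2L\sum_{j=1}^L\tilde g_j.$$

Since $\iint W_j=1$, (4.1) gives

$$\big|\tilde g_j(-\infty,\eta)-\mathbf 1_{\{\eta<-j\}}\big|\le Ce^{-3\nu|\eta+j|/2}.$$

The function $\frac2L\sum_j\mathbf 1_{\{\eta<-j\}}$ equals $a_0$ outside $I$, and differs from it by at most $2/L$ on $I$. Hence

$$|\tilde g(-\infty,\eta)-a_0(\eta)|\le CL^{-1}e^{-\nu\operatorname{dist}(\eta,I)}.$$

This constant $C$ does not depend on $M$, because Proposition 4.1 uses only (H1)–(H4). We fix $M$ larger than it, which gives (3.5).

Next, $\sum_je^{-2\nu|X-X_j|}\le C_Mw$. By (4.1) and (3.9), $\tilde g$ satisfies (3.4) with $C_ML^{-1}$ in place of $L^{-1/2}$. We fix $L$ so large that $C_ML^{-1}\le L^{-1/2}$ and $\varepsilon\le\varepsilon_0$. The last bound in (4.1) and Lemma 3.3 then provide a constant $K_0=K_0(L,G_0)$ that is independent of $g$. Thus $\tilde g\in\mathcal F(g)$.

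*A fixed point solves (3.1).* Let $g\in\mathcal F(g)$, and put $F=(D+1)\Omega-\partial_1R$. By (3.2) and Lemma 3.1, $SF=0$. So $e^{(c+2)\tau}F/V_2$ is constant along each trajectory.

As $\tau\to-\infty$, (3.7) shows that $x_1$ and $x_2$ are comparable to $e^{(c+2)\tau}$ and $e^{(c-2)\tau}$, respectively. Moreover,

$$\frac{x_1F}{V_2}=\frac{(D+1)\Omega}{mv_2}-\frac{G\lambda_\xi}{v_2}\longrightarrow0,$$

because $(D+1)\Omega$ and $G$ are bounded, $m\to\infty$ and $\lambda_\xi\to0$. Hence $F=0$. ∎

### 5.2. The regularity and the growth of the profile

We return to the variables $x$, and let $\Phi_\tau$ denote the flow of $V$. Constants may now depend on $L$ and $G_0$.

*Proof of Theorem 1.2 (ii).* Let $g$ be given by Proposition 5.1, and put $\gamma=\nu/4$. Extend $\psi$ and $\Omega$ as odd functions of $x_1$ and of $x_2$.

*The velocity.* In the quadrant,

$$|\Omega|+|x_1\partial_1\Omega|+|x_2\partial_2\Omega|\le C\prod_{i=1,2}\min\{x_i,1/x_i\}^{\nu/2}.$$

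Thus $\Omega\in C^\gamma(\mathbb R^2)$. For $r\ge1$, the $C^\gamma$ norm of $\Omega(r\,\cdot)$ on $\{1/2\le|x|\le2\}$ is $O(r^{-\gamma})$.

The function $\psi$ is continuous and vanishes on the axes, so $\Delta\psi=\Omega$ in $\mathbb R^2$ by reflection. By (3.7), $\psi=2x_1x_2+o(|x|^2)$ at the origin, and $\psi=O(|x|^{2-\nu/2})$ at infinity. Schauder estimates give

$$U\in C^{1,\gamma}_{\rm loc},\qquad \nabla U(0)=\operatorname{diag}(2,-2),\qquad |\nabla U|\le C\langle x\rangle^{-\gamma}.$$

Also, $x\cdot V=v_1x_1^2+v_2x_2^2\ge\frac{c-2}2|x|^2$.

*The density.* Put $f=V_2-(c-2)x_2$, which vanishes at the origin together with its gradient. By (3.8), in the quadrant,

$$R(x)=G_0\lim_{\tau\to\infty}e^{(c-2)\tau}(\Phi_{-\tau}x)_2=G_0x_2-G_0\int_0^\infty e^{(c-2)\tau}f(\Phi_{-\tau}x)\,d\tau.$$

The eigenvalues of $\nabla V(0)$ are $c\pm2$. On a fixed ball, $\nabla V\circ\Phi_{-\tau}-\nabla V(0)$ decays exponentially in $C^\gamma$. Gronwall's inequality gives $\|\Phi_{-\tau}\|_{C^{1,\gamma}}\le Ce^{-(c-2)\tau}$ on that ball, and hence

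$$\|f\circ\Phi_{-\tau}\|_{C^{1,\gamma}}\le Ce^{-(1+\gamma)(c-2)\tau}.$$

The formula therefore extends $R$ to a $C^{1,\gamma}_{\rm loc}$ function on $\mathbb R^2$. It has the symmetry (1.4) and satisfies $\nabla R(0)=G_0e_2$.

*The pressure.* The field $V\Omega$ is continuous, and it is $C^1$ off the axes. So (3.1) holds in $\mathbb R^2$ in the sense of distributions. Thus the $C^\gamma_{\rm loc}$ field $(1-c)U+V\cdot\nabla U+Re_2$ is curl-free. It equals $-\nabla P$ for some $P\in C^{1,\gamma}_{\rm loc}$, and (1.3) holds.

*The growth.* Let $|x|=1$ and $\tau\ge0$. The decay of $\nabla U$ implies that $|\Phi_\tau x|$ is comparable to $e^{c\tau}$, and that $|(\nabla\Phi_\tau(x))^{-1}|\le Ce^{-c\tau}$. Differentiating $R\circ\Phi_\tau=e^{(c-2)\tau}R$ gives $|\nabla R|\le C\langle x\rangle^{-2/c}$. Integrating the first equation of (3.1) along trajectories then gives $|\Omega|\le C\langle x\rangle^{-1/c}$.

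The Biot–Savart integral of $-\Omega$, with the kernel normalized to vanish at $x=0$, converges and is $O(\langle x\rangle^{1-1/c})$. Its difference from $U$ is harmonic, sublinear and zero at the origin, so it vanishes. Since $1/c=1+\alpha$, this proves (1.6). ∎
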